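\documentclass[aps,pra,onecolumn,notitlepage,amsmath,amssymb]{revtex4-2}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\jp}[1]{\langle #1\rangle}
\begin{document}

\title{Confinement-induced resonance from the many-body Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The confinement-induced resonance of bosons in a harmonic waveguide or slab is derived from the exact many-body Hamiltonian in the thermodynamic limit. For repulsive potentials of finite range, including hard spheres, we prove that the zero-temperature pressure at low density agrees with that of a strictly one- or two-dimensional gas having the scattering length of the confined two-body problem. Up to logarithms, the relative error is at most the chemical potential divided by the oscillator quantum. The three-dimensional scattering length need not be small compared with the oscillator length. In the waveguide, this establishes the Lieb-Liniger equation of state with Olshanii's denominator and gives the energy to second order in the density on both sides of the resonance. In the slab, it corrects the constant in the resonance denominator obtained from the generalized Gross-Pitaevskii equations.
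\end{abstract}

\maketitle

\section{Introduction}

Virtual transverse excitations change the interaction of tightly trapped atoms and produce the confinement-induced resonance (CIR). The effect was found in the two-body problem for cylindrical \cite{Olshanii} and flat \cite{Petrov} traps, and it has been observed \cite{Haller}. The two-body coupling constant is usually inserted into a low-dimensional many-body model without an estimate of the error.

Cherny \cite{Cherny} obtained both resonance denominators directly in the chemical potential, using the generalized Gross-Pitaevskii (GGP) equations. The leading CIR correction also appears in Bogoliubov theory \cite{Ilg}. Both schemes are approximations for a weakly interacting condensate. They do not describe the fermionized gas found near the resonance in one dimension.

Rigorous reductions of the many-body problem were given by Lieb, Seiringer, and Yngvason \cite{LSY} and Seiringer and Yin \cite{SY} for elongated traps, and by Schnee and Yngvason \cite{Schnee} for flat ones. They require $a/l\to0$, where $a$ is the three-dimensional (3D) scattering length and $l$ is the trap width. They give the leading order, which does not resolve the CIR constants. Chen, Wu, and Zhang \cite{CWZ} reached second order and found a CIR-type term. Their result concerns smooth potentials in a thin periodic box in the Gross-Pitaevskii scaling, again with $a/l\to0$. In the thermodynamic limit, expansions beyond leading order have been proved for strictly one-dimensional (1D) \cite{ARS} and two-dimensional (2D) \cite{FGJMO} gases.

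Here we prove the reduction for both geometries in the thermodynamic limit, with an error small enough to resolve the CIR and without assuming $a\ll l$. We deform the 3D potential into a low-dimensional one while keeping the confined scattering length fixed. The energy then hardly changes, because the pair density at short distances is nearly proportional to the squared two-body solution. This factorization is familiar from Refs.~\cite{CS,Tan}; our task is to bound its error in the exact ground state.

Section~\ref{sec:model} states the theorem, and Sec.~\ref{sec:GF} treats the two-body problem. The proof is given in Sec.~\ref{sec:proof}, with the bounds on correlation functions deferred to the Appendix. Sections~\ref{sec:1D} and \ref{sec:2D} apply the result to the two geometries.

\section{Many-body Hamiltonian and the main result}
\label{sec:model}

We put $\hbar=m=\omega=1$, so that the oscillator length is $l=1$. A point is written as $r=(x,y)$, with $d=1$ or $2$ free coordinates $x$ and $k=3-d$ trapped coordinates $y$. The Hamiltonian is
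\begin{equation}
H_N=\frac12\sum_i\left(-\Delta_i+y_i^2-k\right)+\sum_{i<j}V(r_i-r_j),
\end{equation}
with period $L$ in $x$. Let $E_N$ be its ground-state energy and $\Omega=\min_N(E_N-\mu N)$. The pressure $P(\mu)=-\lim_{L\to\infty}\Omega/L^d$ is the Legendre transform of the energy density $e(n)$, where $n$ is the $d$-dimensional density \cite{Ruelle}.

All wavefunctions are divided by the transverse ground states, whose squares are included in the measure. The kinetic and trap energies then combine into $\frac12\sum_i\int|\nabla_i\Psi|^2$. The center of mass of a pair separates, and the relative motion is governed by $h_0+V$, where
\begin{equation}
h_0=-\Delta+y\cdot\nabla_y,\qquad d\nu=(2\pi)^{-k/2}e^{-y^2/2}\,dx\,dy .
\end{equation}
Integrals over the relative coordinate are taken with $d\nu$ unless stated otherwise.

Let $V\ge0$ be radial, nonzero, and of range $r_0$. For bounded $V$, let $f>0$ be the zero-energy scattering solution, $(h_0+V)f=0$, whose components in the excited transverse modes decay as $|x|\to\infty$. We normalize it so that its transverse average at $|x|=t\ge r_0$ is
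\begin{equation}
F(t)=t-a_1\quad(d=1),\qquad F(t)=\ln(t/a_2)\quad(d=2).
\end{equation}
This defines the confined scattering length $a_d\le r_0$. The flux is $\int Vf=c_d$, with $c_1=2$ and $c_2=2\pi$. For unbounded $V$, including hard cores, $a_d$ is the increasing limit of its values for $\min(V,M)$ as $M\to\infty$.

Let $P_d$ and $e_d$ refer to a strictly $d$-dimensional gas with scattering length $a_d$. One may take the Lieb-Liniger gas \cite{LL} if $a_1<0$, hard rods \cite{Girardeau} if $a_1\ge0$, and hard discs if $d=2$. Any other nonnegative radial potential with the same $a_d$ and range at most $K$ is also allowed.

\begin{theorem}\label{thm}
Let $K\ge1$ and $r_0\le K\min(a,1)$. There are positive constants $c,C$, depending only on $K$, and an absolute constant $p$ such that
\begin{equation}\label{main}
|P(\mu)-P_d(\mu)|\le C\,\frac{\mu^3}{a}\ln^p\frac1\mu\qquad\text{for }0<\mu\le ca .
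\end{equation}
In this range both pressures are at least $c\mu^2/a$, and for $d=1$ also at least $c\mu^{3/2}$.
\end{theorem}

Thus the relative error is at most $\mu/\hbar\omega$, up to logarithms. The three-body attraction found in perturbation theory \cite{Mazets} contributes a term of order $a^2n^3\sim\mu^3/a$ at weak coupling, so we expect the power in Eq.~(\ref{main}) to be optimal.

For $n\le c$, the theorem implies
\begin{equation}\label{energy}
\frac{e(n)}{e_d(n)}-1=O\!\left(an\ln^p\frac1{an}\right),\qquad\text{and for }d=1\text{ also }\quad O\!\left(\frac{n^3}{a}\ln^p\frac1n\right).
\end{equation}
Indeed, $P(\mu)/\mu$ is nondecreasing, and a maximizer of $\mu n-P(\mu)$ has $P(\mu)/\mu\le n$. Hence it satisfies $\mu\le Can$, and also $\mu\le Cn^2$ if $d=1$. Suppose $P\ge(1-\eta)P_d$ in this range. Convexity gives $P(\mu)\ge P_d((1-\eta)\mu)$, so $e\le e_d/(1-\eta)$. Exchanging the two gases gives the opposite bound.

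\section{Green's function and the two-body problem at zero energy}
\label{sec:GF}

Until the end of Sec.~\ref{sec:proof}, $V$ is bounded, and no constant depends on its height. We treat two cases together: the confined gas of the theorem, and a strictly $d$-dimensional gas with range at most $K$. In the latter case $k=0$ and $r=x$. Define
\begin{equation}
R_0=2K,\quad \kappa=\frac1{F(R_0)},\quad F_+(t)=F(\max(t,R_0)),\quad b=\min(C_1\kappa,R_0),
\end{equation}
where $C_1$ is a large constant. We write $\jp y=1+|y|$. Since $F(K)\ge0$, we have $\kappa\le C$ and $F_+(2t)\le CF_+(t)$.

\subsection{Bounds on the scattering solution}

\begin{lemma}\label{lem:f}
For the confined gas, $ca\le\kappa\le Ca$. In both cases $f\le1/\kappa+C(1+|r|)$ everywhere, $|\nabla f|\le C|r|$ for $|r|\ge R_0$, and
\begin{align}
|f-1/\kappa|&\le C(|r|+1/|r|), && |r|\ge b,\label{f1}\\
|f-F(|x|)|+|\nabla(f-F(|x|))|&\le C\jp y e^{-c|x|}, && |x|\ge R_0,\label{f2}\\
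f&\ge c_0F_+(|x|), && |r|\ge b.\label{f3}
\end{align}
\end{lemma}

\emph{Proof.} Let $k>0$. The heat kernel of $h_0$ with respect to $d\nu$ is
\begin{equation}\label{mehler}
p_\tau(r,r')=\frac{e^{-|x-x'|^2/4\tau}}{(4\pi\tau)^{d/2}}M_\tau,\qquad
M_\tau=(1-e^{-2\tau})^{-k/2}\exp\left[\frac{y'^2}2-\frac{|y'-e^{-\tau}y|^2}{2(1-e^{-2\tau})}\right].
\end{equation}
The scattering solution satisfies
\begin{equation}\label{LS}
f(r)=\frac1\kappa+\int G(r,r')V(r')f(r')\,d\nu(r'),\qquad
G=\int_0^\infty d\tau\left[\frac{e^{-R_0^2/4\tau}}{(4\pi\tau)^{d/2}}-p_\tau\right].
\end{equation}
On the excited transverse modes this is the inversion of $h_0$. On the lowest mode $G$ reduces to $[F(|x-x'|)-F(R_0)]/c_d$, and Newton's theorem fixes the constant.

Let $|r'|\le K$. For $\tau\le1$, Eq.~(\ref{mehler}) gives $p_\tau\le C\tau^{-3/2}e^{-c|r-r'|^2/\tau}$, with an extra factor $\tau^{-1/2}$ for the gradient. For $\tau\ge1$, it gives $|M_\tau-1|+|\nabla_yM_\tau|\le C\jp ye^{-\tau}$. Therefore
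\[
-C|r-r'|^{-1}-C(1+|r|)\le G\le C(1+|r|).
\]
This proves the upper bound on $f$, and Eq.~(\ref{f1}) for $|r|\ge2r_0$. The gradient is bounded in the same way. The kernel for $f-F$ contains the factor $M_\tau-1$, and integrating $e^{-x^2/16\tau-\tau}$ over $\tau$ gives Eq.~(\ref{f2}).

Testing the scattering equation with a cutoff at $|r|\sim r_0$ gives $c_d\le Cr_0/\kappa$, so $\kappa\le Ca$. For the converse we may assume $\kappa$ small, so that $f\ge1/(2\kappa)$ on the sphere $|r|=R_0$. The energy of $f$ inside this sphere is $\oint f\partial_nf\le C/\kappa$. By the variational principle for the 3D scattering length \cite{Dyson}, it is at least $ca/\kappa^2$. Thus $\kappa\ge ca$, and $b\ge2r_0$ for large $C_1$.

For $k=0$ the same bounds on $f$ follow from $0\le f'\le F'$ and $f=F$ for $|x|\ge K$.

Finally, the maximum principle gives $f\ge F(|x|)-F(K)$ for $|x|\ge K$. Together with Harnack's inequality and Eq.~(\ref{f1}), this yields $f\ge c/\kappa$ on $|r|=R_0$. The maximum principle extends that bound to the exterior. For $b<|r|<R_0$, Eq.~(\ref{f1}) gives $|\kappa f-1|\le C/C_1$. These estimates prove Eq.~(\ref{f3}). $\square$

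We also need the variational formula, valid for $t\ge C$,
\begin{equation}\label{cap}
\min_{u=1\text{ at }|x|=t}\ \int_{|x|<t}\left(|\nabla u|^2+Vu^2\right)=\frac{c_d}{F(t)}\left[1+O(e^{-ct})\right].
\end{equation}
The bilinear form of $u$ and $f$ equals $c_d$, so the Cauchy-Schwarz inequality and Eq.~(\ref{f2}) give the lower bound. For the upper bound, cut off $f-F$ near $|x|=t$ and divide by $F(t)$.

\subsection{The resonance denominators}

Let $k>0$ and $|r|,|r'|\le r_0\ll1$. Then
\[
p_\tau=(4\pi\tau)^{-d/2}(1-e^{-2\tau})^{-k/2}e^{-|r-r'|^2/4\tau}\left[1+O\!\left(r_0^2/(1+\tau)\right)\right].
\]
Subtracting the free 3D kernel, we obtain
\begin{align}
G&=-\frac{(2\pi)^{k/2}[1+O(r_0^2)]}{4\pi|r-r'|}+G_0+O(r_0),\nonumber\\
G_0&=\int_0^\infty\frac{d\tau}{(4\pi\tau)^{d/2}}\left[e^{-R_0^2/4\tau}-(1-e^{-2\tau})^{-k/2}+(2\tau)^{-k/2}\right].\nonumber
\end{align}
The free-space solution $\varphi$ obeys $\varphi+(4\pi|r|)^{-1}*(V\varphi)=1$ and $\int V\varphi\,d^3r=4\pi a$. Multiply Eq.~(\ref{LS}) by $V\varphi$ and integrate over $d^3r$. The result is
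\[
(2\pi)^{k/2}c_d\,[1+O(a^2)]=4\pi a\,[1/\kappa+c_dG_0+O(a)].
\]
For $d=1$, the integral representation of the zeta function gives $2G_0=-R_0-\zeta(1/2)/\sqrt2$. For $d=2$, we use $\int_0^\infty(e^{-z/u}-1+e^{-u})\,du/u=-2\gamma-\ln z$, where $\gamma$ is Euler's constant. Hence
\begin{align}
a_1&=-\frac1a-\frac{\zeta(1/2)}{\sqrt2}+O(a),\label{a1}\\
\ln a_2^2&=-\frac{\sqrt{2\pi}}a+\ln\frac{4\pi}B-2\gamma+O(a),\label{a2}
\end{align}
where
\[
\ln\frac B{2\pi}=\int_0^\infty\frac{du}u\left[(1-e^{-u})^{-1/2}-1+e^{-u}-u^{-1/2}\right].
\]
These are the known two-body formulas \cite{Olshanii,Petrov}, supplied with remainders. The value $B=0.9049\ldots$ is given in Ref.~\cite{Cherny}.

\section{Comparison with a low-dimensional gas}
\label{sec:proof}

Assume $\mu\le c\kappa$, and put
\begin{equation}
\xi=\mu^{-1/2},\qquad\Lambda=\ln(1/\mu),\qquad n_0=\mu F(\xi).
\end{equation}
We take $L\ge C\xi$. The notation $A\lesssim A'$ means $A\le C\Lambda^pA'$ for some absolute $p$.

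\subsection{Interpolation at fixed scattering length}

Let $f_W=1/\kappa+w(|x|)$. Here $w$ is a fixed smooth subharmonic function, equal to a positive constant for $|x|\le R_0$ and to $F(|x|)-F(R_0)$ for $|x|\ge2R_0$. A suitable convex function of $F(|x|)-F(R_0)$ has these properties. The potential $W=\Delta f_W/f_W$ has scattering length $a_d$, is supported in $R_0\le|x|\le2R_0$, and satisfies $0\le W\le C\kappa$.

Since $W$ does not depend on $y$, its pressure $P_W$ is exactly that of a $d$-dimensional gas. We shall prove, in both cases of Sec.~\ref{sec:GF}, that
\begin{equation}\label{goal}
|\Omega_V-\Omega_W|\lesssim L^d\mu^3/\kappa .
\end{equation}

For $0\le s\le1$, define
\begin{equation}
f_s=(1-s)f+sf_W,\qquad V_s=\frac{(1-s)Vf+sWf_W}{f_s}.
\end{equation}
Then $0\le V_s\le V+W$ and $(h_0+V_s)f_s=0$, so all $V_s$ have the same scattering length. The bounds of Lemma~\ref{lem:f} and Eq.~(\ref{cap}) hold for $f_s$ and $V_s$, uniformly in $s$.

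For $b\le t\le\xi$, introduce the correlation factor and its energy density:
\begin{equation}
j_t=\min\left(1,\frac{f_s}{c_0F_+(t)}\right),\qquad \mathsf e_t=|\nabla j_t|^2+V_sj_t^2+t^{-2}(1-j_t)^2 .
\end{equation}
Being the minimum of two supersolutions, $j_t$ satisfies $(h_0+V_s)j_t\ge0$. By Eq.~(\ref{f3}), $j_t=1$ for $|x|\ge t$. Testing the equation for $f_s$ with $1-j_t$ gives $\int(|\nabla j_t|^2+V_sj_t^2)\le c_d/[c_0F_+(t)]$. The Poincar\'e inequality in $x$ bounds the last term of $\mathsf e_t$. Consequently,
\begin{equation}\label{cost}
\int\jp y^{10}\,\mathsf e_t\lesssim1/F_+(t).
\end{equation}
The weight costs only logarithms, because $\mathsf e_t$ is polynomially bounded in the Gaussian tail $|y|>\Lambda$.

Let $N$ minimize $E_N-\mu N$ for the potential $V_s$, and let $\Psi_N>0$ be the normalized ground state. Denote its $\alpha$-particle density by $\rho_\alpha$, and put $Y=1+\sum_{i\le\alpha}|y_i|$. The following lemma is proved in the Appendix.

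\begin{lemma}\label{lem:rho}
Let $\alpha=2$ or $3$. If $|x_i-x_j|\le t$ for all $i,j\le\alpha$, then
\begin{equation}\label{rho}
\rho_\alpha\lesssim\mu^\alpha F_+(t)^\alpha\,Y^5 .
\end{equation}
In addition, $\rho_2\le Cn_0^2Y^2\kappa f_s(r_1-r_2)$.
\end{lemma}

\subsection{The exact equation for the pair wavefunction}

We first remove the tails of $f_s-f_W$. Let $R=C_2\Lambda$ with $C_2$ large, and let $\vartheta$ be a smooth cutoff equal to $1$ for $|r|\le R/2$ and to $0$ for $|r|\ge R$. Put
\begin{equation}
g=f_W+\vartheta(f_s-f_W),\qquad v=\partial_s\ln g=\vartheta\,(f_W-f)/g .
\end{equation}
Then $g=F(|x|)$ for $|x|\ge R$, and $g\le1/\kappa+CR$ for $|x|\le R$. The residual is
\[
q=(h_0+V_s)g=(1-\vartheta)(V_s-W)f_W+[h_0,\vartheta](f_s-f_W).
\]
It is supported where $|x|\le R$ and either $|x|\ge R/4$ or $|y|\ge R/4$. There $g\ge c$, and Eq.~(\ref{f2}) and the Gaussian measure give
\begin{equation}\label{q}
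\int\jp y^{10}(|q|+|\partial_sq|)\le\mu^{10}.
\end{equation}

Let $r$ and $Z$ be the relative and center-of-mass coordinates of particles 1 and 2. We regard
\begin{equation}
\chi(r)=\frac{\Psi_N}{g(r)\,\Psi_{N-2}(r_3,\ldots,r_N)}
\end{equation}
as a vector in the Hilbert space of functions of $(Z,r_3,\ldots,r_N)$ with weight $L^{-d}N(N-1)\Psi_{N-2}^2$. Bose symmetry gives $\chi(-r)=\chi(r)$. The function $\rho(r)=g^2\|\chi\|^2$ is the pair density averaged over $Z$. On this Hilbert space, define the nonnegative forms
\[
\mathcal A(u)=\tfrac14\|\nabla_Zu\|^2+\tfrac12\sum_{j\ge3}\|\nabla_ju\|^2,\qquad
\mathcal B_r(u)=\mathcal A(u)+\sum_{i\le2<j}\jp{u,V_s(r_i-r_j)u}.
\]
The Schr\"odinger equation becomes
\begin{equation}\label{pair}
\int g^2\left[\jp{\nabla\chi,\nabla u}+\mathcal B_r(\chi,u)\right]=\int(\lambda g^2-gq)\jp{\chi,u}
\end{equation}
for test functions $u$ supported in $|x|\le\xi$. Here $\lambda=E_N-E_{N-2}$, and $0\le\lambda\le2\mu$ by the choice of $N$. Equation~(\ref{pair}) is an exact counterpart of the GGP equation for the pair wavefunction.

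We call
\begin{equation}
\varepsilon(r)=g^2\left[\|\nabla\chi\|^2+\mathcal B_r(\chi)\right]\ge0
\end{equation}
the excess energy density. Differentiating the definition of $q$ gives $g^2\partial_sV_s=\operatorname{div}_\nu(g^2\nabla v)+g\,\partial_sq-vgq$, where $\operatorname{div}_\nu$ is the divergence for the measure $\nu$. Insert this into the Hellmann-Feynman formula, integrate by parts, and use Eq.~(\ref{pair}) with $u=v\chi$. We find
\begin{equation}\label{HF}
\frac1{L^d}\frac{dE_N}{ds}=\frac12\int\rho\,\partial_sV_s=\int v\,(\varepsilon-\lambda\rho)+\frac12\int(\partial_sq+vq)\frac\rho g .
\end{equation}
The last integral is negligible by Eqs.~(\ref{rho}) and (\ref{q}). It remains to bound $\varepsilon$ on the support of $v$.

\subsection{Decay of the excess energy}

\begin{lemma}\label{lem:decay}
For $b\le t\le R$, we have $\int_{|r|<t}\varepsilon\lesssim\mu^3\kappa^{-2}t$.
\end{lemma}

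\emph{Proof.} We derive a differential inequality of Morrey's type \cite{Morrey} and integrate it inward from the healing length $\xi$. Let $\mathcal D_t$ be either the region $|x|<t$ with $2R\le t\le\xi/2$, or the ball $|r|<t$ with $b\le t\le1/2$. Define
\[
\mathcal V(t)=\int_{\mathcal D_t}g^2,\qquad D(t)=\int_{\mathcal D_t}g^2\|\nabla\chi\|^2,\qquad I(t)=\int_{\mathcal D_t}g^2\mathcal B_r(\chi).
\]
Their derivatives are the corresponding boundary integrals.

Let $\bar\chi$ be the mean of $\chi$ over $\partial\mathcal D_t$ with weight $g^2$. By convexity, $\mathcal A(\bar\chi)\le I'/\mathcal V'$. Let $\beta$ be the Poincar\'e constant for even functions on this boundary, so that
\[
\oint g^2\|\chi-\bar\chi\|^2\le\beta^2\oint g^2\|\nabla_{\rm tan}\chi\|^2 .
\]

We compare $\chi$ with $J\bar\chi$, where $J=\min_{i\le2<j}j_t(r_i-r_j)$ is a nearest-neighbor factor in the spirit of Dyson \cite{Dyson}. The squared gradients of $J$, the interaction with the other particles times $J^2$, and $t^{-2}(1-J)^2$ are each bounded by $C\sum_{i\le2<j}\mathsf e_t(r_i-r_j)$. We claim that
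\begin{equation}\label{three}
\sum_{i\le2<j}\jp{\bar\chi,\mathsf e_t(r_i-r_j)\bar\chi}\lesssim\frac{\mu^3F_+(t)^3}{F_+(t)^2}\,\frac1{F_+(t)}=\mu^3
\end{equation}
after averaging over $r$ in $\mathcal D_t$ or in $\partial\mathcal D_t$.

To see this, bound $\bar\chi^2$ by the boundary mean of $\chi^2$. Integration over particles $4,\ldots,N$ then produces $\rho_3/g^2$, with $g\ge cF_+(t)$. The three longitudinal separations are at most $C\max(t,R_0)$, so Eq.~(\ref{rho}) gives the first factor. The remaining Gaussian integrations leave a density for $y_i-y_3$ that is at most $C\jp{y_i-y_3}^{10}$ times the standard Gaussian. Equation~(\ref{cost}) then gives the second factor.

Now test Eq.~(\ref{pair}) with $\chi-J\bar\chi$ on $\mathcal D_t$. For almost every $t$,
\begin{align}
D+I={}&\int_{\mathcal D_t}g^2\left[\jp{\nabla\chi,\bar\chi\nabla J}+\mathcal B_r(\chi,J\bar\chi)\right]
+\oint g^2\jp{\partial_n\chi,\chi-J\bar\chi}\nonumber\\
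&+\int_{\mathcal D_t}(\lambda g^2-gq)\jp{\chi,\chi-J\bar\chi}.\nonumber
\end{align}
Two contributions must be estimated with their exact constants. The part of $\mathcal B_r$ in which the derivatives act on $\bar\chi$ is at most
\[
[I\,\mathcal V\mathcal A(\bar\chi)]^{1/2}\le\tfrac12I+\tfrac12(\mathcal V/\mathcal V')I' .
\]
The boundary term with $\chi-\bar\chi$ is at most $\beta D'/2$, since $D'$ is the sum of its normal and tangential parts. The other terms are bounded by the Cauchy-Schwarz inequality, Eqs.~(\ref{rho}), (\ref{q}), and (\ref{three}), and $\jp{\chi,J\bar\chi}\ge0$. For $X=D+I/2$ we obtain
\begin{equation}\label{ode}
X\le\max\left(\frac{\mathcal V}{\mathcal V'},\frac\beta2\right)X'+(X\Theta)^{1/2}+(tX'\Theta)^{1/2}+\Theta,\qquad
\Theta\lesssim\mu^3F_+(t)^2\nu(\mathcal D_t).
\end{equation}

Suppose that an increasing function $\Pi(t)$ satisfies
\begin{equation}\label{Pi}
\Theta\lesssim\Pi,\qquad \Pi/\Pi'\ge\max(\mathcal V/\mathcal V',\ \beta/2,\ ct).
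\end{equation}
Young's inequality with parameter $1/\Lambda$ turns Eq.~(\ref{ode}) into
\[
(1-2/\Lambda)X\le\Pi\,dX/d\Pi+C\Lambda^p\,\Pi .
\]
Integration from $t_1$ to $t_2>t_1$ gives
\begin{equation}\label{mono}
\frac{X(t_1)}{\Pi(t_1)}\le\left[\frac{\Pi(t_2)}{\Pi(t_1)}\right]^{2/\Lambda}\left[\frac{X(t_2)}{\Pi(t_2)}+C\Lambda^{p+1}\right].
\end{equation}
In each application $\Pi(t_2)/\Pi(t_1)\le\mu^{-C}$, so the first factor is bounded.

Consider first the regions $|x|<t$, on whose boundaries $g=F(t)$ is constant. For $d=1$, evenness and the Gaussian Poincar\'e inequality give $\beta\le1$, while $\mathcal V/\mathcal V'\ge ct$. Thus $\Pi=\mu^3\mathcal V$ satisfies Eq.~(\ref{Pi}). For $d=2$, we have $\beta\le t$ and $\mathcal V/\mathcal V'\le t/2+CR^4/t$. We can then take $\Pi=\mu^3\kappa^{-2}(t^2+2CR^4)$.

To start the integration, test Eq.~(\ref{pair}) with $\chi$ times the square of a cutoff at $|x|\sim\xi$. This gives
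\[
X(\xi/2)\le C\mu\int_{|x|<\xi}\rho+O(\mu^{10})\lesssim\Pi(\xi/2).
\]
Equation~(\ref{mono}) now yields $X(2R)\lesssim\mu^3\kappa^{-2}$, which proves the lemma for $t\ge1/2$.

If $b<1/2$, we continue with the balls. For large $C_1$, Lemma~\ref{lem:f} gives $\kappa g\le1.1$ in the ball and $\kappa g\ge0.9$ on its boundary. For $k>0$, the full weight, including the Gaussian, is therefore at most twice its minimum on the boundary. For $k=0$, it is radial and nondecreasing. In either case $\beta\le t$ and $\mathcal V/\mathcal V'\le t$. Hence $\Pi=\mu^3\kappa^{-2}t$ satisfies Eq.~(\ref{Pi}), and Eq.~(\ref{mono}) completes the proof. $\square$

\subsection{The pressure}

By Lemma~\ref{lem:f}, $|v|\lesssim\kappa/|r|$ for $b\le|r|\le R$. For $|r|\le b$, the inequality $g\ge sf_W$ gives $|v|\le C/s$. By Eq.~(\ref{rho}), the bound of Lemma~\ref{lem:decay} also holds with $\lambda\rho$ in place of $\varepsilon$. Summing over dyadic shells in Eq.~(\ref{HF}) and using $c\mu\le b\le C\kappa$, we find
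\begin{equation}\label{dOmega}
L^{-d}\,|d\Omega/ds|\lesssim\mu^3/(\kappa s).
\end{equation}
Here we used that $\Omega$ is a minimum over finitely many $N$ (see the Appendix). Its derivative therefore equals that of a minimizing $E_N$ for almost every $s$, and it vanishes if that $N$ is below 2. Integrating Eq.~(\ref{dOmega}) from $s_0=\mu^4$ to $1$ costs one logarithm.

The interval $0\le s\le s_0$ needs two one-sided estimates. First, $V_{s_0}\le V+Cs_0W$. The ground state for $V$, used as a trial state, gives
\[
\Omega(s_0)-\Omega(0)\lesssim L^ds_0\mu^2/\kappa .
\]
Second, in the core $|r|\le b$ we have $-2\le v\le f_W/f_s$, so the last statement of Lemma~\ref{lem:rho} gives $v\rho\le C$ there. Since $\varepsilon\ge0$, Eq.~(\ref{HF}) and Lemma~\ref{lem:decay} imply $d\Omega/ds\ge-CL^d$. Thus $\Omega(0)-\Omega(s_0)\le CL^ds_0$. This proves Eq.~(\ref{goal}).

At fixed $L$, the energies and scattering lengths converge when a hard core or a 1D delta function is approximated by bounded potentials. Our constants are uniform, so Eq.~(\ref{goal}) extends to these cases. Applying it to the confined gas and to the reference gas, with the same $W$, proves Eq.~(\ref{main}).

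Finally, a constant trial function gives $P_W\ge\mu^2/(2\int W)\ge c\mu^2/\kappa$. For $d=1$, placing one particle in each of a row of separated intervals of length $C\xi$ gives $P_W\ge c\mu^{3/2}$. By Eq.~(\ref{goal}), $P$ and $P_d$ inherit these bounds. Theorem~\ref{thm} is proved.

\section{The resonance in a waveguide}
\label{sec:1D}

\subsection{The Lieb-Liniger regime}

We now restore the units. The Lieb-Liniger energy density $e_{\rm LL}$ is concave and increasing in the coupling constant $-2\hbar^2/(ma_1)$ and vanishes with it. A relative error in the coupling thus causes at most the same relative error in the energy. For small $a/l$ and $nl$, Eqs.~(\ref{energy}) and (\ref{a1}) give
\begin{equation}\label{LLresult}
e(n)=e_{\rm LL}(n;g_{\rm 1D})\left[1+O\!\left(\frac{a^2}{l^2}\right)+O\!\left(na\ln^p\frac1{na}\right)\right],\qquad
g_{\rm 1D}=\frac{2\hbar^2a}{ml^2}\left[1+\frac{\zeta(1/2)\,a}{\sqrt2\,l}\right]^{-1}.
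\end{equation}
This holds uniformly in the Lieb-Liniger parameter $mg_{\rm 1D}/(\hbar^2n)$. When that parameter is fixed, the denominator changes the energy by a relative amount of order $a/l$. Both errors are then of order $a^2/l^2$, up to logarithms. Olshanii's correction is therefore present in the exact ground-state energy, also at intermediate coupling.

\subsection{The chemical potential near the resonance}

Now fix $V$ and $l$, with no smallness condition on $a/l$, and let $n\to0$. Hard rods have $e_1=(\pi^2\hbar^2n^3/6m)(1-na_1)^{-2}$ \cite{Girardeau}. The Lieb-Liniger gas has the same energy up to a relative error $O(n^3|a_1|^3)$ \cite{LL,ARS}. The second bound in Eq.~(\ref{energy}) gives
\begin{equation}\label{e1D}
e(n)=\frac{\pi^2\hbar^2n^3}{6m}\left[1+2na_1+3(na_1)^2+O\!\left((nl)^3\ln^p\frac1{nl}\right)\right].
\end{equation}
Since $e$ is convex, difference quotients with relative step $(nl)^{3/2}$ bound the chemical potential from both sides:
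\begin{equation}\label{mu1D}
\mu=\frac{\pi^2\hbar^2n^2}{2m}\left[1+\frac83na_1+O\!\left((nl)^{3/2}\ln^p\frac1{nl}\right)\right].
\end{equation}
The leading deviation from the free-fermion value changes sign exactly at the two-body resonance $a_1=0$.

Both signs occur for hard spheres of diameter $a$. Equation~(\ref{a1}) gives $a_1<0$ for $a\ll l$. For $a\ge6l$ and $|x|<a/2$, a trial function in Eq.~(\ref{cap}) vanishes on a transverse disc of Gaussian measure above $1/2$. By the Poincar\'e inequality, its energy is at least that for a 1D barrier of height $\hbar\omega/2$ and width $a$. Hence $a_1\ge a/2-\sqrt2\,l\coth[a/(2\sqrt2\,l)]>0$.

The case $k=0$ of Eq.~(\ref{goal}) shows that Eq.~(\ref{e1D}) also holds for a strictly 1D gas with any nonzero, even, repulsive potential of finite range, with $l$ replaced by that range. The term $2na_1$ was proved by Agerskov, Reuvers, and Solovej \cite{ARS}, who listed the universality of the next term as their first open problem. Equation~(\ref{e1D}) settles it for this class of potentials.

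\section{The resonance in a slab}
\label{sec:2D}

\subsection{The pressure}

We return to oscillator units, fix $V$, and let $\mu\to0$. By Theorem~\ref{thm}, the confined gas and the gas of hard discs of diameter $a_2$ have the same pressure to all orders in $1/\ln\mu$.

For a nonnegative radial 2D potential of finite range, Fournais \emph{et al.} \cite{FGJMO} proved that
\[
e_2(n)=2\pi n^2\delta_0\left[1+\left(2\gamma+\tfrac12+\ln\pi\right)\delta_0+o(\delta_0)\right],\qquad
\frac1{\delta_0}=\left|\ln\frac{na_2^2}{|\ln(na_2^2)|}\right| .
\]
A Legendre transformation and Theorem~\ref{thm} give
\begin{equation}\label{P2D}
P(\mu)=\frac{\mu^2}{8\pi}\left[\ln\frac4{\mu a_2^2}-2\gamma-\frac12+o(1)\right].
\end{equation}

\subsection{The chemical potential}

Convexity in $\mu$ alone does not justify differentiating Eq.~(\ref{P2D}) to the accuracy we need. We use convexity in the coupling as well.

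The scattering length $a_2(\sigma)$ of the potential $\sigma W$ is smooth in $\sigma>0$, with positive derivative. The functions $P_{\sigma W}(\mu)/\mu^2+\ln\mu/(8\pi)$ are convex in $\sigma$. By Ref.~\cite{FGJMO}, they converge to $-\ln a_2(\sigma)/(4\pi)+\text{const}$. Their difference quotients over intervals shrinking to $\sigma=1$ therefore converge to the derivative of this limit.

The dilated potential $e^{-2h}W(e^{-h}x)$ has pressure $e^{-4h}P_W(e^{2h}\mu)$ and scattering length $e^ha_2$. By Eq.~(\ref{goal}), it can be replaced by the potential $\sigma W$ with $a_2(\sigma)=e^ha_2$. Consequently, as $\mu,h\to0$,
\[
P(e^{2h}\mu)=e^{4h}\left[P(\mu)-\frac{\mu^2h}{4\pi}\,(1+o(1))\right]+O(\mu^3\Lambda^p).
\]
Taking $h=\pm\sqrt\mu$ and using convexity in $\mu$, we obtain $n=2P/\mu-\mu/(8\pi)+o(\mu)$. In terms of $u=m\mu/(4\pi\hbar^2n)$, this reads
\begin{equation}\label{u}
\frac1u+\ln u=-\ln(\pi na_2^2)-2\gamma-1+o(1).
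\end{equation}
This is Popov's relation \cite{Popov}, now proved for the confined 3D gas at any fixed $a/l$. For small $a/l$, Eq.~(\ref{a2}) turns it into
\begin{equation}\label{delta}
\frac1u+\ln u=\frac{\sqrt{2\pi}\,l}a-\ln\frac{4\pi^2nl^2}B-1+O\!\left(\frac al\right)+o(1),
\end{equation}
where $o(1)$ refers to $n\to0$ at fixed $V$ and $l$.

The GGP equations give the same left-hand side, with $\sqrt{2\pi}\,l/a-\ln(8\pi^2nl^2/B)$ on the right \cite{Cherny}. Their two-body constant $B$ is thus confirmed. The full resonance denominator is smaller than the GGP value by the many-body constant $1-\ln2$.

\section{Conclusions}

For dilute repulsive bosons, the confined two-body scattering length determines the many-body equation of state with relative accuracy $\mu/\hbar\omega$, up to logarithms. This yields the CIR beyond weak coupling in a waveguide, Eqs.~(\ref{LLresult})--(\ref{mu1D}), and the corrected denominator in a slab, Eq.~(\ref{delta}).

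The proof requires $V\ge0$ and small $nl^d$, and we have not optimized its constants. A repulsive potential has $a\le r_0$. Near the resonance, $a_d$ therefore depends on the shape of $V$, and the exact two-body value must replace the expansions (\ref{a1}) and (\ref{a2}).

The zero-range limit at fixed $a/l$ requires attraction, and the gas is then only metastable. That limit, including the smoothed maximum at $l/a=\sqrt{2/\pi}$ found in Ref.~\cite{Cherny}, is not covered by the theorem.

\appendix

\section{Two- and three-particle densities}

Here we prove Lemma~\ref{lem:rho}, a ground-state analog of Ruelle's bounds \cite{Ruelle}. The ingredients are local exclusion \cite{LPS}, localization in Fock space \cite{Lewin}, and the Schr\"odinger inequality for reduced densities \cite{HO}. The potential is $V_s$ throughout.

\subsection{Energy of a cell}

Put two particles in a longitudinal cube of side $L_0\ge C$ with Neumann boundary conditions. Fix the transverse center of mass, and fix $x_2$ at distance at least $L_0/4$ from the boundary. Let $u$ be the wavefunction as a function of $r$, and let $\bar u$ be its mean.

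Let $\eta(x)$ be a cutoff equal to $1$ for $|x|\le L_0/8$ and to $0$ for $|x|\ge L_0/4$. By the Poincar\'e inequality, the energy of $\bar u+\eta(u-\bar u)$ is at most $C$ times that of $u$. By Eq.~(\ref{cap}), it is at least $c\bar u^2/F(L_0)$. Apply the Poincar\'e inequality again, first in $r$ and then in $x_2$, and note that $L_0^2\le CL_0^dF(L_0)$. It follows that the two-body energy is at least $c/[L_0^dF(L_0)]$.

For $N'\ge2$ particles, the sum of all pair Hamiltonians is at most $N'-1$ times the full Hamiltonian. Their energy is therefore at least $cN'/[L_0^dF(L_0)]$.

Tile the torus with cubes of volume $L_0^d\simeq\delta/n_0$, where $\delta$ is a small constant. We have $n_0\xi^d\ge c$, and $n_0$ is small when $\mu/\kappa$ is small. Hence $C\le L_0\le\xi$, and
\begin{equation}\label{cell}
H_{\rm cell}\ge(c\mu/\delta)\max(N'-1,0).
\end{equation}
In particular, the minimizing $N$ is at most $Cn_0L^d$.

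\subsection{Local particle number}

Let $\theta(x)^2=\frac12e^{-|x-x_0|/\xi}$, $\tilde\theta^2=1-\theta^2$, and $S=\sum_i\theta(x_i)^2$. Given a wavefunction $\Phi$ and a subset of the particles, multiply $\Phi$ by $\tilde\theta_i$ for each particle in the subset and by $\theta_i$ for each other particle. Apply the inequality $H-\mu N\ge\Omega$ to the particles in the subset, and sum over all subsets. This gives
\[
\Omega\int\Phi^2\le\int\Big[\tfrac12\sum_i|\nabla_i(\tilde\theta_i\Phi)|^2+\sum_{i<j}\tilde\theta_i^2\tilde\theta_j^2V_{s,ij}\Phi^2-\mu\sum_i\tilde\theta_i^2\Phi^2\Big].
\]
We subtract this from the form of $H_N-\mu N$ and use three elementary relations:
\begin{gather*}
|\nabla(\theta\Phi)|^2+|\nabla(\tilde\theta\Phi)|^2=|\nabla\Phi|^2+(|\nabla\theta|^2+|\nabla\tilde\theta|^2)\Phi^2,\\
|\nabla(\theta\Phi)|^2\ge\tfrac12\theta^2|\nabla\Phi|^2-|\nabla\theta|^2\Phi^2,\qquad
|\nabla\tilde\theta|^2\le|\nabla\theta|^2\le\mu\theta^2/4 .
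\end{gather*}
The result is
\begin{align}
\jp{\Phi,(H_N-\mu N-\Omega)\Phi}&\ge\int\Big[\tfrac14\sum_i\theta_i^2|\nabla_i\Phi|^2+\sum_{i<j}\theta_i^2V_{s,ij}\Phi^2-2\mu S\Phi^2\Big]\nonumber\\
&\ge2\mu\int(S-S_0)\Phi^2,\qquad S_0=Cn_0\xi^d\ge1.\nonumber
\end{align}
The last step uses Eq.~(\ref{cell}) with $\delta$ small, together with the fact that $\theta$ varies by a bounded factor within a cell.

For $\Phi=e^S\Psi_N$, the left-hand side equals $\frac12\int\sum_i|\nabla_iS|^2\Phi^2\le\mu\int S\Phi^2$. The ground-state averages therefore obey $\jp{Se^{2S}}\le2S_0\jp{e^{2S}}$. Splitting at $S=4S_0$ gives $\jp{e^{2S}}\le2e^{8S_0}$, and hence
\begin{equation}\label{mom}
\jp{S^\alpha}\le C(n_0\xi^d)^\alpha .
\end{equation}

\subsection{Pointwise bounds}

Dropping the interaction between the first $\alpha$ particles and the rest increases the heat kernel. Thus, pointwise,
\[
\Psi_N\le e^{\tau E_N}\left(e^{-\tau H_\alpha}\otimes e^{-\tau H_{N-\alpha}}\right)\Psi_N .
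\]
Take the $L^2$ norm in the last $N-\alpha$ variables and use $E_N-E_{N-\alpha}\le\alpha\mu$. For $\phi=\sqrt{\rho_\alpha}$ this gives
\begin{equation}\label{sub}
\phi\le e^{\alpha\mu\tau}e^{-\tau H_\alpha}\phi .
\end{equation}

First drop the potential in Eq.~(\ref{sub}) and choose $\tau=\xi^2+\ln Y$. The transverse kernel then has bounded $L^2$ norm, and the longitudinal kernel averages over distances of at least $\xi$. By Eq.~(\ref{mom}) and H\"older's inequality, the integral of $\rho_\alpha$ over any product of cubes of side $\xi$ is at most $C(n_0\xi^d)^\alpha$. The Cauchy-Schwarz inequality now gives
\begin{equation}\label{crude}
\phi\le Cn_0^{\alpha/2}Y^{\alpha\mu}.
\end{equation}

To obtain the suppression at short distances, put $t_*=c\xi/\sqrt\Lambda$ and $j_{ij}=j_{t_*}(r_i-r_j)$. The functions
\[
U_2=j_{12},\qquad U_3=(j_{12}j_{13}j_{23})^{1/2}
\]
satisfy $H_\alpha U_\alpha\ge0$ in the sense of distributions. For $U_2$ this was noted in Sec.~\ref{sec:proof}. For $U_3$, write $w_{ij}=\nabla_i\ln j_{ij}$ and compute
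\[
\frac{H_3U_3}{U_3}\ge\frac12\sum_{i<j}\left(V_{s,ij}+|w_{ij}|^2\right)-\frac18\sum_i\Big|\sum_{j\ne i}w_{ij}\Big|^2\ge0 .
\]

Consider the free diffusion of the $\alpha$ particles in the Feynman-Kac formula. Let $T$ be the first time at which all their longitudinal separations are at least $t_*$, and put $\mathcal K=\exp(-\int_0^T\sum_{i<j}V_{s,ij}\,d\tau)$. Since $U_\alpha=1$ at time $T$, the supersolution property gives $\mathbb E\,\mathcal K\le U_\alpha$.

From any configuration, the particles separate within a time $t_*^2$ with probability bounded below. Hence $\mathbb E\,e^{6\mu\Lambda T}\le C$ if the constant in $t_*$ is small. Moreover, $T$ is independent of the transverse motion, so $\mathbb E[Y_T\mid T]\le CY$.

We apply optional stopping to Eq.~(\ref{sub}), followed by H\"older's inequality. Using $\mathcal K\le1$, Eq.~(\ref{crude}), and $\alpha\mu\Lambda\le1$, we find
\begin{equation}\label{final}
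\phi\le\mathbb E\left[\mathcal Ke^{\alpha\mu T}\phi_T\right]
\le(\mathbb E\,\mathcal K)^{1-1/\Lambda}\left(\mathbb E\left[e^{\alpha\mu\Lambda T}\phi_T^\Lambda\right]\right)^{1/\Lambda}
\le Cn_0^{\alpha/2}\,Y\,U_\alpha^{1-1/\Lambda}.
\end{equation}

If $|x_i-x_j|\le t$, Lemma~\ref{lem:f} and $F(\xi)\lesssim F(t_*)$ give $j_{ij}\lesssim YF_+(t)/F(\xi)$. This upper bound is at least $c\mu$, and $\mu^{-1/\Lambda}=e$, so the exponent $-1/\Lambda$ costs only a constant. Since $n_0=\mu F(\xi)$, Eq.~(\ref{rho}) follows. For $\alpha=2$, Eq.~(\ref{final}) also gives $\rho_2\le Cn_0^2Y^2j_{12}\le Cn_0^2Y^2\kappa f_s$. This proves Lemma~\ref{lem:rho}.

\end{document}
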